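# Suffix Trees Cannot Be Built in Real Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weiner's algorithm maintains the suffix tree of a growing text over a fixed alphabet in constant amortized time per letter. Whether constant worst-case time is possible is a long-standing open problem. The best known bound is $O(\log\log n)$, due to Breslauer and Italiano. We prove that this bound is optimal. Our lower bound is unconditional and holds in the cell-probe model, for binary texts, with randomization and with no restriction on space. It applies to any algorithm that reports the length of the longest repeat involving the newest letter, even if each answer may be given $\log^{1-\varepsilon}n$ letters late.

## 1. Introduction

Weighted ancestor search generalizes predecessor search, so in general trees it needs $\Omega(\log\log n)$ time in near-linear space. Static suffix trees escape this barrier. Constant query time is possible when nodes are weighted by string depth [GLN14, BKPR21]. Bille, Nekrich and Pissis [BNP24] proved the same for nodes weighted by frequency. In particular, they find in constant time the longest prefix of a given substring that occurs at least $f$ times.

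We ask whether the barrier can also be escaped while the tree is being built. Following Weiner [Wei73], let the text grow at the left, so that after $s$ steps it is $T_s=c_sc_{s-1}\cdots c_1$. Define

$$\operatorname{rep}(s)=\text{the length of the longest prefix of }T_s\text{ that occurs at least twice in }T_s .$$

This is the query of [BNP24] with $f=2$, asked about the newest suffix. It is also the string depth at which the new leaf joins the suffix tree. If the letters are written left to right instead, it is the length of the longest repeating suffix.

### Previous work

For a fixed alphabet, Weiner's algorithm takes $O(n)$ total time, but one letter can cost $\Theta(n)$. The following worst-case bounds per letter are known, where $\sigma$ is the alphabet size.

| Reference | Time per letter |
|---|---|
| Amir, Kopelowitz, Lewenstein, Lewenstein [AKLL05] | $O(\log n)$ |
| Breslauer, Italiano [BI13] | $O(\log\log n)$ for $\sigma=O(1)$ |
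| Kopelowitz [Kop12] | $O(\log\log n+\log\log\sigma)$ expected |
| Kucherov, Nekrich [KN17] | $O(\log\log n)$ for $\sigma\le\log^{1/4}n$ |
| Fischer, Gawrychowski [FG15] | $O(\log\log n+(\log\log\sigma)^2/\log\log\log\sigma)$ |

In 2005, Amir et al. described the quest for a *real-time* construction, with $O(1)$ worst-case time per letter, as over three decades old. Kucherov and Nekrich [KN17] state the problem as open and expect a negative answer. Work from 2026 still gives the bounds above as the state of the art [KK26, KN26].

Real-time *indexing* is possible with other data structures [KN17, KN26], and a space lower bound for computing $\operatorname{rep}$ is known [BGKK26]. To my knowledge, no superconstant time lower bound was known for any fixed alphabet.

### Model

We use the cell-probe model. Memory consists of $2^w$ cells of $w$ bits. In each step the algorithm receives a letter and makes adaptive probes. A probe inspects one cell and may overwrite it. Computation is free, and all state between steps is kept in memory.

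The algorithm knows an upper bound $n$ on the text length and has free access to a random string $\rho$. Its initial memory may depend arbitrarily on $n$ and $\rho$. Lower bounds in this model apply to the word RAM with any instruction set.

An algorithm has **cost** $t\ge1$ if, for every input and every step, the expected number of probes in that step is at most $t$. It has **delay** $d\ge0$ if it outputs its answer for step $s$ during step $s+d$. On a RAM, answers found earlier can simply be queued. Logarithms are binary.

### Results

**Theorem 1.** Let $\log n\le w\le 2^{(\log n)^{1/4}}$. Suppose an algorithm with cost $t$ and delay $d$ computes $\operatorname{rep}$ on binary texts of length at most $n$, each answer being correct with probability at least $2/3$. Then

$$t=\Omega\!\left(\log\frac{\log n}{(d+1)\log w}\right).$$

This holds even if correctness is required only when $\operatorname{rep}(s)\le\log n$.

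**Corollary 2.** On a word RAM with $w=\Theta(\log n)$, the optimal worst-case time per letter for maintaining a suffix tree is $\Theta(\log\log n)$. This holds for deterministic algorithms over any fixed alphabet with $\sigma\ge2$, and for expected time per letter over any integer alphabet with $2\le\sigma\le n^{O(1)}$. It remains true with delay $\log^{1-\varepsilon}n$, for any fixed $\varepsilon>0$.

Section 5 derives the corollary and further tight bounds.

### Idea of the proof

A direct reduction from predecessor search fails. Spelling out a query takes $\Theta(\log n)$ letters, which gives even a real-time algorithm $\Theta(\log n)$ probes.

We therefore split the query into a long key $x$ and a short selector $y$. The key arrives first. The selector then chooses one of so many independent collections of search problems that the work done on $x$ is almost useless. After that, each single letter asks for the answer to another search problem in the chosen collection, always with the same key $x$.

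The main task is to show that these searches cannot share probes. We give each cell a *rarity*, which measures how seldom a random query reads it. Each search consists of $\Theta(\log\log n)$ binary decisions. We show that each decision, with constant probability, forces a probe in its own range of rarities. These ranges are disjoint, so the costs add.

We borrow geometrically shrinking epochs from Fredman and Saks [FS89], the publication of popular cells from Pătraşcu and Thorup [PT06], and the information argument behind round elimination [MNSW98, SV08]. The additional ingredients are the accounting by rarity and a way to estimate rarities from a short message.

## 2. The hard input

Put $\ell=\log n$ and $R=\ell/((d+1)\log w)$. Since $t\ge1$, we may assume that $R$ exceeds a large constant. Then $\ell$ and $w$ are large too.

### Three letters suffice

We use the alphabet $\{\#,0,1\}$, encoded by

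$$\#\mapsto110,\qquad 0\mapsto000,\qquad 1\mapsto010.$$

In an encoded text, $11$ occurs only at the start of the codeword of $\#$. So if a text begins with $\#$, its value of $\operatorname{rep}$ is that of its encoding divided by three and rounded down.

The given algorithm thus yields one for three-letter texts of length at most $n/3$, with delay $d$ and cost $O(t)$. It is correct with probability at least $2/3$ whenever the text begins with $\#$ and the answer is at most $\ell/4$.

From now on, $t$ denotes the cost of this algorithm, rounded up to an integer. We assume $t\le w$, since otherwise there is nothing to prove.

### Parameters

Let $\beta=\lceil8\log w\rceil$ and $B=2^\beta\ge w^8$. Define $h_s=5\cdot2^s-4$, so that $h_0=1$ and $h_s=2h_{s-1}+4$. Let $r$ be the largest integer with

$$\beta h_r\le\min\left\{\frac{\sqrt\ell}{5},\ \frac{\ell}{25(d+1)}\right\}.$$

Since $\log w\le\ell^{1/4}$ and $R\le\ell$, we have $r\ge\frac14\log R-O(1)$, and we may assume $r\ge1$. **It suffices to prove $t=\Omega(r)$.** Set

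$$h=h_r,\qquad k=\beta h,\qquad K=2^k=B^h,\qquad g=k+d,\qquad m=gh .$$

Then

$$h\le k\le g\le\beta m=k(k+d)\le\ell/12\le w. \tag{1}$$

A **key** $x$ is a string of $\beta m$ bits, viewed as $m$ digits of $\beta$ bits each. Write $x_{\le j}$ for its first $j$ digits. A **selector** $y$ is a string of $k$ bits.

### Trees of intervals

Call the integers $1,\dots,m$ **levels**. For $i=1,\dots,g$, **window** $i$ is the interval of levels

$$[(g-i)h+1,\ (g-i+1)h].$$

Windows with larger indices thus contain smaller levels.

Each window is the root of a complete binary tree of intervals, of height $r$. An interval $J=[a,b]$ of height $s\ge1$ contains $h_s$ levels and has the children

$$J^0=[a,\ a+h_{s-1}-1],\qquad J^1=[a+h_{s-1}+2,\ b-2].$$

Both children lie in $[a,b-2]$, and two unused levels separate them. The leaves are single levels.

For each non-leaf interval $J=[a,b]$, draw a table $D_J$ of $KB^a$ uniform bits. Its entries $D_J[y,v]$ are indexed by a selector $y$ and a string $v$ of $a$ digits. All bits of all tables are independent.

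A pair $(x,y)$ defines a **path** in each window. The path starts at the root and moves from $J=[a,b]$ to $J^\xi$, where $\xi=D_J[y,x_{\le a}]$. Let $j_i(x,y)$ be the level at which the path in window $i$ ends. This level is less than $m$.

Every interval on the path has left endpoint at most $j_i(x,y)$. Hence

$$x'_{\le j}=x_{\le j}\ \text{ for } j=j_i(x,y)\quad\Longrightarrow\quad j_i(x',y)=j. \tag{2}$$

### The text

The **records** are the distinct strings

$$\#^i\,y\,x_{\le j_i(x,y)},$$

over all $i$, $x$ and $y$. The level of such a record is $j_i(x,y)$. There are at most $KB^j$ records of level $j$.

To prepend a string means to feed its letters from last to first. The input has three phases.

1. Prepend all records in decreasing order of level, breaking ties lexicographically.
2. Prepend a uniformly random key $x$.
3. Prepend a uniformly random selector $y$, and then $g+d$ copies of $\#$.

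Here $x$, $y$, the tables and $\rho$ are independent. Phase 3 has $k+g+d=2g$ steps.

By (1), each record has length at most $\ell/4$, and so do phases 2 and 3 together. There are at most $2KB^m\le2n^{1/6}$ records. The input therefore has fewer than $n/3$ letters.

**Lemma 3.** For $1\le i\le g$, after the $i$-th $\#$ of phase 3, the value of $\operatorname{rep}$ is $i+k+\beta j_i(x,y)$.

*Proof.* Put $j=j_i(x,y)$. The text is $\#^iyx$ followed by the records. The record $\#^iyx_{\le j}$ shows that $\operatorname{rep}\ge i+k+\beta j$.

Any second occurrence of a prefix longer than $i$ begins with $i$ copies of $\#$ followed by a bit. It therefore starts in a record $\#^{i'}y'v$ with $i'\ge i$, exactly $i$ letters before $y'$. The string $y'v$ is shorter than $yx$ and is followed by $\#$ or by the end of the text. So the match has length $i+\operatorname{lcp}(yx,y'v)$, where $\operatorname{lcp}$ is the length of the longest common prefix.

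We check that this $\operatorname{lcp}$ is at most $k+\beta j$.

- If $i'>i$, then $v$ has fewer than $j$ digits.
- If $y'\ne y$, the match ends within the selector.
- If $i'=i$, $y'=y$ and $v$ begins with $x_{\le j}$, then $v=x_{\le j}$ by (2).
- In the remaining case, $v$ does not begin with $x_{\le j}$. ∎

We call the algorithm's output for this value, produced $d$ steps later, the **$i$-th answer**. All $g$ answers are produced during phase 3. Each is correct with probability at least $2/3$.

## 3. Counting probes by rarity

Let $\omega$ consist of $\rho$ and all the tables. It determines the memory $M$ after phase 1.

For a key $x$, let $\alpha(x)$ list the cells written during phase 2, with their contents at the end of that phase. This list depends on $\omega$ and $x$ but not on $y$. Its expected number of entries is at most $\beta mt\le w^2$.

Set $q=48gt=O(w^2)$. For any memory state $M'$, define $\operatorname{Test}(M',\alpha,y)$ as follows. Overwrite $M'$ with the list $\alpha$, and run phase 3 with selector $y$ and random string $\rho$. Abort if the run attempts more than $q$ probes.

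A probe to a cell is a **read** if the cell is not listed in $\alpha$ and has not been written earlier in the test. The run is determined by $\rho$, $\alpha$, $y$ and the values of $M'$ at the cells read.

The **true test** is $\operatorname{Test}(M,\alpha(x),y)$. By Markov's inequality it aborts with probability at most $2gt/q=1/24$. Thus, for each $i$,

$$\Pr[\text{the true test gives the correct $i$-th answer}]\ge\frac23-\frac1{24}=\frac58. \tag{3}$$

Let $P(x,y)$ be the set of cells read by the true test. For fixed $\omega$, define

$$p(c)=\Pr_{x,y}[c\in P(x,y)],\qquad \lambda(c)=\min\left\{j\in\mathbb Z_{\ge0}:\ p(c)\ge\frac1{KB^j}\right\},$$

with $\lambda(c)=\infty$ if $p(c)=0$. We call $\lambda(c)$ the **rarity** of $c$. It depends only on $\omega$.

Since $\sum_cp(c)\le q$,

$$|\{c:\lambda(c)\le j\}|\le qKB^j. \tag{4}$$

For any set $C$ of cells that does not depend on $(x,y)$, a union bound gives

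$$\Pr_{x,y}\big[\text{some }c\in P(x,y)\cap C\text{ has }\lambda(c)>j\big]\le\frac{|C|}{KB^j}. \tag{5}$$

The next lemma is the core of the proof. Its probabilities are over $\omega$, $x$ and $y$.

**Lemma 4.** Let $J=[a,b]$ be a non-leaf interval in window $i$, and let $\xi=D_J[y,x_{\le a}]$. Let $\mathcal R_J$ be the event that the path of $(x,y)$ visits $J$. Let $\mathcal Q_J$ be the event that all of the following hold:

- the path visits $J$;
- the true test gives the correct $i$-th answer;
- no cell of $P(x,y)$ has rarity in $J\setminus J^\xi$.

Then $\Pr[\mathcal Q_J]\le\frac12\Pr[\mathcal R_J]+O(w^{-2})$, with an absolute implied constant.

**Proof of Theorem 1 from Lemma 4.** Write the path in window $i$ as $J_{i,0}\supset J_{i,1}\supset\dots\supset J_{i,r}$. For $0\le s<r$, call the pair $(i,s)$ *charged* if some cell of $P(x,y)$ has rarity in $J_{i,s}\setminus J_{i,s+1}$.

Window $i$ has $2^s\le w$ intervals at depth $s$, and the path visits exactly one of them. Sum Lemma 4 over these intervals. The probability that the $i$-th answer is correct and $(i,s)$ is not charged is then at most $\frac12+O(1/w)$. By (3),

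$$\Pr[(i,s)\text{ is charged}]\ge\frac58-\frac12-O(1/w)\ge\frac19 .$$

For every outcome, the $gr$ sets $J_{i,s}\setminus J_{i,s+1}$ are pairwise disjoint. Each cell has only one rarity, so $|P(x,y)|$ is at least the number of charged pairs. Taking expectations gives

$$48gt=q\ge\mathbb E|P(x,y)|\ge gr/9 .$$

Hence $t\ge r/432$. ∎

## 4. Proof of Lemma 4

We describe an observer who guesses $\xi$ correctly on almost all of $\mathcal Q_J$, although the observer has almost no information about $\xi$.

Draw $B^{b-1}$ uniform **sample keys** $x^1,x^2,\dots$, independently of each other and of everything else. Let $Z$ consist of these samples, $\rho$, and all tables other than $D_J$. Then $Z$, $D_J$, $x$ and $y$ are mutually independent. The event $\mathcal R_J$ is determined by $(Z,x,y)$.

The observer will see $(Z,x,y)$ and two messages $G$ and $A$, defined in Step 3.

### Step 1: An approximation of the memory

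A path that ends outside $J$ never visits $J$. So the records of level greater than $b$ do not depend on $D_J$. They are fed first, and therefore the memory $M_{\rm old}$ just after them is determined by $Z$.

All remaining records have level at most $b-2$. Let $U$ be the set of cells written while they are fed. There are at most $2KB^{b-2}$ such records, each of length at most $w$, so

$$\mathbb E|U|\le2KB^{b-2}\,wt .$$

Let $\mathcal B_1$ be the event that some $c\in P(x,y)\cap U$ has $\lambda(c)>b$. Applying (5) for each $\omega$ and averaging gives

$$\Pr[\mathcal B_1]\le 2w^2/B^2 .$$

Let $F=\{c:\lambda(c)<a\}$. Define the memory $\widetilde M$ to agree with $M$ on $F$ and with $M_{\rm old}$ elsewhere. Since $M$ and $M_{\rm old}$ agree outside $U$,

$$\text{outside }\mathcal B_1,\quad \widetilde M[c]=M[c]\ \text{ for all }c\in P(x,y)\text{ with }\lambda(c)\notin J. \tag{6}$$

For any key $x'$, let $\widetilde P(x')$ be the set of cells read by $\operatorname{Test}(\widetilde M,\alpha(x'),y')$ for at least one selector $y'$. Here $\alpha(x')$ is still the true list, obtained from $M$. The set $\widetilde P(x')$ depends only on $\omega$ and $x'$, and has at most $qK$ elements.

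### Step 2: Estimating rarities

For $a\le j\le b-2$, define

$$C_j=\bigcup_{u=1}^{B^{j+1}}\widetilde P(x^u),\qquad X_j=\{c\in\widetilde P(x):\lambda(c)\le j\}\setminus C_j .$$

The set $C_j$ is a sampled approximation of the cells of rarity at most $j$. The set $X_j$ contains those it misses for the actual key. We bound both kinds of error.

*Rare cells of $C_j$ are seldom read.* Let $\mathcal B_2$ be the event that, for some $j\in[a,b-2]$, some $c\in P(x,y)\cap C_j$ has $\lambda(c)>j+2$. The set $C_j$ does not depend on $(x,y)$, and $|C_j|\le qKB^{j+1}$. By (5),

$$\Pr[\mathcal B_2]\le hq/B=O(w^3/B).$$

*Few cells are missed.* Fix $\omega$ and a cell $c$. Let $\pi$ be the probability that $c\in\widetilde P(x')$ for a uniform key $x'$. The actual key and the samples are independent, so

$$\Pr[c\in\widetilde P(x)\setminus C_j]=\pi(1-\pi)^{B^{j+1}}\le B^{-(j+1)} .$$

Summing over the cells counted in (4) gives

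$$\mathbb E|X_j|\le qK/B. \tag{7}$$

Define the estimate $e(c)$ as the least $j\in[a,b-2]$ with $c\in C_j\cup X_j$, and put $e(c)=\infty$ if there is none. The definitions give

$$c\in\widetilde P(x)\ \text{ and }\ a\le\lambda(c)\le b-2\quad\Longrightarrow\quad e(c)\le\lambda(c), \tag{8}$$

and

$$\text{outside }\mathcal B_2,\quad \lambda(c)\le e(c)+2\ \text{ for all }c\in P(x,y). \tag{9}$$

### Step 3: The observer's guess

The two messages are as follows.

- $G$ lists the cells of $F$ with their contents in $M$. It also contains $\alpha(x^u)$ for every sample key. It is a function of $(Z,D_J)$.
- $A$ contains $\alpha(x)$ and the sets $X_a,\dots,X_{b-2}$. It is a function of $(Z,D_J,x)$.

Neither message depends on $y$. From the view $V=(Z,x,y,G,A)$, the observer can compute $F$ and $\widetilde M$, then every $C_j$ by simulation, and hence $e$.

The observer runs $\operatorname{Test}(\widetilde M,\alpha(x),y)$ and guesses a child of $J$ by two rules.

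1. At the first read of a cell $c\notin F$ with $e(c)<\infty$, stop and guess the child that meets $[e(c),e(c)+2]$. At most one child does, because two unused levels separate the children.
2. If there is no such read, convert the $i$-th answer into a level using Lemma 3, and guess the child containing that level.

If the applicable rule gives no child, the observer guesses $J^0$.

**Claim.** On $\mathcal Q_J\setminus(\mathcal B_1\cup\mathcal B_2)$, the guess is $J^\xi$.

*Proof.* Let $c^*$ be the first cell read by the true test whose rarity lies in $J$, if there is one. Consider any cell $c$ that the true test reads before $c^*$, or any cell it reads if $c^*$ does not exist.

By (6), $\widetilde M[c]=M[c]$. Moreover, $c$ does not trigger rule 1. Indeed, if $\lambda(c)<a$, then $c\in F$. If $\lambda(c)>b$, then (9) forces $e(c)>b-2$, so $e(c)=\infty$.

By induction on the probes, the observer's run coincides with the true test until it requests $c^*$, or to the end if $c^*$ does not exist.

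Suppose $c^*$ exists. Then it lies in both $P(x,y)$ and $\widetilde P(x)$, and it is not in $F$. The event $\mathcal Q_J$ implies $\lambda(c^*)\in J^\xi\subseteq[a,b-2]$. By (8) and (9),

$$e(c^*)\le\lambda(c^*)\le e(c^*)+2 .$$

So rule 1 applies and selects $J^\xi$.

Suppose $c^*$ does not exist. Then the observer obtains the true test's $i$-th answer, which is correct on $\mathcal Q_J$. It reveals $j_i(x,y)\in J^\xi$, so rule 2 selects $J^\xi$. ∎

### Step 4: The observer knows almost nothing about $\xi$

Write $H$ for entropy and $I$ for mutual information. We use three standard facts [CT06].

- Entropy is at most the expected length of any prefix-free encoding.
- If $Y_1,\dots,Y_N$ are independent given $W$, then $\sum_uI(Y_u;S\mid W)\le I(Y_1,\dots,Y_N;S\mid W)$. We call this superadditivity.
- By Pinsker's inequality, the joint distribution of $(Y,S)$ is within total variation distance $\sqrt{I(Y;S)}$ of the product of its marginals.

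Each list in the messages has a prefix-free encoding with $O(w)$ bits per entry and one terminating bit. By (4), $|F|\le qKB^{a-1}$. Since $b-a<h$ and $K=B^h$, the number of samples is $B^{b-1}\le KB^{a-1}$. Each sample contributes at most $w^2$ entries in expectation. Therefore

$$H(G)=O(w^3KB^{a-1}).$$

By (7) and $K\ge B$,

$$H(A)=O\big(h+w(w^2+hqK/B)\big)=O(w^4K/B).$$

For a string $v$ of $a$ digits, let $D^v=D_J[\,\cdot\,,v]\in\{0,1\}^K$. These $B^a$ columns are independent given $Z$. The key $x$ is uniform and independent of $(Z,D_J,G)$. Superadditivity gives

$$I(D^{x_{\le a}};G\mid Z,x)=B^{-a}\sum_vI(D^v;G\mid Z)\le B^{-a}H(G).$$

By the chain rule,

$$I(D^{x_{\le a}};G,A\mid Z,x)\le B^{-a}H(G)+H(A)=O(w^4K/B).$$

The $K$ bits of $D^{x_{\le a}}$ are independent given $(Z,x)$. The selector $y$ is uniform and independent of $(Z,D_J,x,G,A)$. A second use of superadditivity gives

$$I(\xi;G,A\mid Z,x,y)\le\frac1K\,I(D^{x_{\le a}};G,A\mid Z,x)=O(w^4/B)=O(w^{-4}).$$

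The bit $\xi$ is uniform and independent of $(Z,x,y)$, so $I(\xi;V)=O(w^{-4})$. By Pinsker's inequality, replacing $\xi$ with a fair bit independent of $V$ changes the probability of any event defined by $(\xi,V)$ by $O(w^{-2})$. Both $\mathcal R_J$ and the guess are determined by $V$. Hence

$$\Pr[\mathcal R_J\text{ and the guess is }J^\xi]\le\tfrac12\Pr[\mathcal R_J]+O(w^{-2}).$$

Together with the Claim, this gives

$$\Pr[\mathcal Q_J]\le\tfrac12\Pr[\mathcal R_J]+O(w^{-2})+\Pr[\mathcal B_1]+\Pr[\mathcal B_2]=\tfrac12\Pr[\mathcal R_J]+O(w^{-2}).$$

This proves Lemma 4 and completes the proof of Theorem 1. ∎

## 5. Consequences

**Corollary 5.** The bound of Theorem 1 holds for deterministic and Las Vegas algorithms for each of the following tasks on binary texts.

1. Maintaining the suffix tree under prepending. It suffices that the algorithm identifies the newly created nodes and the old node at or immediately below the insertion point. Edge labels and string depths are not required.
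2. Reporting the positions of the lexicographic neighbours of each new suffix.
3. Supporting prepending together with the longest frequent prefix queries of [BNP24], even for $f=2$. Here $t$ bounds the cost of one update plus one query.
4. Reporting the length of the longest repeating suffix of a text that grows at the right.
5. Reporting the number of distinct substrings after each letter.
6. Reporting the changes to the set of minimal unique substrings of a text that grows at the right.

*Proof.* Each task yields $\min(\operatorname{rep}(s),\lfloor\log n\rfloor)$ with $O(1)$ additional probes per step.

For tasks 1 and 2, store the first $\lfloor\log n\rfloor$ letters of every $T_s$ in one word. It then suffices to find an earlier suffix that has the longest common prefix with $T_s$. In task 2, one of the two neighbours is such a suffix. In task 1, store in each node the step at which it was created. The leaf of that step remains below the node, so the identified old node supplies such a suffix.

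Tasks 3 and 4 give $\operatorname{rep}(s)$ directly. In task 5, step $s$ increases the count by exactly $s-\operatorname{rep}(s)$.

For task 6, a minimal unique substring ending at position $s$ is the shortest unique suffix, so it has length $\operatorname{rep}(s)+1$. One exists whenever $\operatorname{rep}(s)\le\operatorname{rep}(s-1)$, because deleting either end letter of the shortest unique suffix then gives a repeat. If none exists, then $\operatorname{rep}(s)=\operatorname{rep}(s-1)+1$. ∎

For $w=\Theta(\log n)$ and $d\le\log^{1-\varepsilon}n$, the lower bound is $\Omega(\log\log n)$. Task 1 and the upper bounds of [BI13, Kop12] now give Corollary 2. The $O(\log\log n)$-time algorithms of Köppl and Kucherov [KK26] for tasks 4 and 6 over fixed alphabets are also optimal.

**How much delay is needed?** For $w=\Theta(\log n)$, Theorem 1 rules out constant cost whenever $d=o(\log n/\log\log n)$. On our inputs this range is best possible up to a factor of $O(\log\log n)$.

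To see this, note that the records are distinct, so no repeat contains a whole record together with both adjacent letters. All repeats therefore have length $O(\log n)$, and the suffix tree has height $O(\log n)$. The standard analysis of Weiner's algorithm then bounds the cost of any $u$ consecutive steps by $O(u+\log n)$. Running it behind a queue gives constant cost with delay $O(\log n)$. We do not determine the delay needed for constant cost on arbitrary texts.
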